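\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\D{{\mathcal D}}
\newcommand\Lie[1]{{\mathfrak{#1}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}[theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{\sc Example}

\begin{document}
\title[Regularity of contact and quasiconformal maps]{Regularity of contact and quasiconformal maps on rigid Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every rigid Carnot group the quasiconformal maps whose distortion is close to $1$ are real analytic and form a finite dimensional family. The same holds for nondegenerate contact maps with continuous horizontal derivatives. With no restriction on the distortion, we prove that quasiconformal maps are smooth on all nonabelian free Carnot groups with at least three generators, and on most nilradicals of maximal parabolic subgroups of split simple Lie groups.
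\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a Carnot group of step $s$. Its Lie algebra $\Lie n=\Lie g_{-s}\oplus\dots\oplus\Lie g_{-1}$ is graded, is generated by $\Lie g_{-1}$, and carries an inner product for which the strata are orthogonal. We write $\tau_x$ for the left translations, $\delta_r$ for the dilations, $\mathcal H$ for the left invariant bundle defined by $\Lie g_{-1}$, and $d$ for the Carnot--Carath\'eodory distance. A domain is a connected open set.

A diffeomorphism between domains is a {\it contact map} if it preserves $\mathcal H$, and a vector field is a {\it contact field} if its flow does. The group is {\it rigid} when the smooth contact fields on a domain form a finite dimensional Lie algebra $\Lie p$, which is then the Tanaka prolongation of $\Lie n$ \cite{Tan}. In that case $N$ is an open subset of a homogeneous space of the Lie group $P={\rm Aut}(\Lie p)$, and every smooth contact map is the restriction of an element of $P$ (see Section~\ref{group}).

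Ottazzi and Warhurst \cite[Theorem 1]{OW} proved that $N$ is rigid exactly when no nonzero $X\in\Lie g_{-1}\otimes\C$ has ${\rm rank}\ad X\le1$, and that the $C^2$ contact maps then form a finite dimensional family. They also raised the question of whether rigidity survives in horizontal Sobolev classes. The $C^2$ assumption was lowered to $C^1$ by Austin \cite{Aus} for the flat $(2,3,5)$ distribution, and by Lelmi \cite{Lel} for all rigid groups. According to \cite{KMX2}, Lelmi's result extends to maps that are bilipschitz in the Euclidean sense. As explained in \cite{Lel}, the method requires an assumption on the full Euclidean gradient.

The maps that arise from the metric $d$ come with horizontal derivatives only. A homeomorphism $f$ between domains is {\it $K$-quasiconformal} if at every point $x$
$$
\limsup_{r\to0}\frac{\max\{d(f(x),f(y)) : d(x,y)=r\}}{\min\{d(f(x),f(y)) : d(x,y)=r\}}\le K .
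$$
Such a map has almost everywhere a horizontal differential $A_f(x)\in GL(\Lie g_{-1})$, and hence a {\it distortion tensor}
$$
G_f=|\det A_f|^{-2/n}A_f^{tr}A_f,\qquad n=\dim\Lie g_{-1}.
$$
A continuous map $f$ is a {\it $C^1_H$ contact map} if there is a continuous function $A_f$ with values in $\Lie{gl}(\Lie g_{-1})$ such that $\frac{d}{dt}f(x\exp tX)|_{t=0}=(\tau_{f(x)})_*A_f(x)X$ for all $x$ and all $X\in\Lie g_{-1}$. Our first result concerns all rigid groups and assumes nothing about derivatives in other directions.

\begin{theorem}\label{main1}
Let $N$ be a rigid Carnot group. There is a constant $K_0>1$ such that a map $f$ from a domain of $N$ into $N$ is the restriction of an element of $P$, and in particular is real analytic, in each of the following cases:
\begin{itemize}
\item[(i)] $f$ is a $C^1_H$ contact map and $A_f$ is invertible at one point;
\item[(ii)] $f$ is $K_0$-quasiconformal;
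\item[(iii)] $f$ is quasiconformal and $G_f$ is locally of vanishing mean oscillation.
\end{itemize}
\end{theorem}

Case (i) contains the $C^2$ and $C^1$ theorems above. Case (ii) strengthens, for rigid groups, the smoothness theorem of Capogna and Cowling \cite{CC} and the Liouville theorem \cite[Theorem 2]{OW}, both of which concern $K=1$. Rigidity cannot be dropped: on a nonrigid group the flows of small contact fields give families of arbitrarily large dimension on a ball, with distortion as close to $1$ as we wish. So the rank condition characterises the finite dimensionality of each of the three classes.

The earlier proofs push contact fields forward by $f$, which is not possible here. Instead we measure, on each ball, how far $f$ is from $P$. We show that once this quantity is small at one scale, it becomes smaller at {\it larger} scales. Starting from smaller and smaller scales then forces it to vanish. The resulting statement, Theorem~\ref{flat}, applies to maps that are merely continuous.

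The Regularity Conjecture of Kleiner, M\"uller and Xie \cite{KMX1}, \cite[Conjecture 1.1]{KMX2} asserts that every quasiconformal map of a rigid group is smooth. It is known when the graded automorphisms act conformally on $\Lie g_{-1}$ \cite{Pan,CC}, for products of groups that satisfy it \cite{KMX1}, and for the unipotent upper triangular groups \cite{KMX3}. Theorem~\ref{main1} proves it for all rigid groups when $K\le K_0$. Our second result proves it for all $K$ on a new class of groups.

Suppose that $s\ge2$. Let $X\in\Lie g_{-1}$ and $\mu\in\Lie g_{-s}^*$ be nonzero, and extend $\mu$ by zero to the other strata. We call $(X,\mu)$ a {\it split pair} if there are graded subalgebras $\Lie a,\Lie b$ of $\Lie n$ with
$$
\Lie a\cap\Lie b=\R X,\qquad \Lie a+\Lie b=\ker\mu .
$$
Let $G_0$ be the identity component of the group of graded automorphisms of $\Lie n$.

\begin{theorem}\label{main2}
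Suppose that $G_0$ acts irreducibly on $\Lie g_{-1}$ and that $\Lie n$ has a split pair. Then every quasiconformal map between domains of $N$ is a $C^\infty$ diffeomorphism. The hypotheses hold in the following cases:
\begin{itemize}
\item[(i)] $\Lie n$ is free nilpotent, of any step $s\ge2$, on at least three generators;
\item[(ii)] $\Lie n$ is the nilradical of a maximal parabolic subalgebra of a split real simple Lie algebra, and is neither abelian, nor a Heisenberg algebra, nor one of the two step three nilradicals in $G_2$ and $F_4$.
\end{itemize}
\end{theorem}

In case (i) the graded automorphisms induce all of $GL(\Lie g_{-1})$, so Pansu's theorem puts no pointwise constraint on $A_f$. Nevertheless, for $s\ge3$ it follows that every quasiconformal map between domains is a graded automorphism followed by a translation (Example~\ref{free}). We do not prove the conjecture in full. For instance, free groups on two generators are not covered by Theorem~\ref{main2}.

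To prove Theorem~\ref{main2} we conjugate translations by $f$. A count of Hausdorff dimensions, combined with a degree argument, shows that the top component of the velocity of the resulting flow is constant along certain lines. Comparing Hausdorff and topological dimensions in this way is a theme of Gromov \cite{Gro}, and our count is a geometric counterpart of the weight condition in the pullback theorem of \cite{KMX1}, although we do not use that theorem. The idea of bounding the differential by propagating its size along cosets appears in the work of Xie \cite{Xie}.

Section~\ref{prel} collects what we need about linear equations, the group $P$ and quasiconformal maps. Sections~\ref{proof1} and~\ref{proof2} contain the proofs of Theorems~\ref{main1} and~\ref{main2}.

\section{Preliminaries}\label{prel}

We identify $N$ with $\Lie n$ by the exponential map and write the group law as juxtaposition. For $y\in\Lie n$ we denote by $y_j$ its component in $\Lie g_{-j}$ and by $|y|$ its Euclidean norm. Balls $B(x,r)$ refer to $d$, and $B=B(e,1)$. The homogeneous dimension is $Q=\sum_j j\dim\Lie g_{-j}$, and $|S|$ is the Haar measure of a set $S$. The left invariant field defined by $X\in\Lie n$ is $\tilde X$.

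We shall use the following standard fact (see the proof of \cite[Lemma 1.40]{FS}). Given a basis $X_1,\dots,X_n$ of $\Lie g_{-1}$, there is a constant $c$ such that every $y\in N$ can be written as
\begin{equation}\label{word}
y=\exp(t_1X_{i_1})\cdots\exp(t_kX_{i_k}),\qquad k\le c,\quad |t_l|\le c\,d(e,y).
\end{equation}

\subsection{Contact vector fields}

Using the left invariant frame, we regard a vector field as a function $u$ with values in $\Lie n$. It is a contact field if and only if $\D u=0$, where
$$
(\D u)_{ij}=\tilde X_iu_j+[X_i,u_{j-1}],\qquad 1\le i\le n,\quad 2\le j\le s .
$$
The pullback of $u$ by $\tau_x\delta_r$ is $u^{x,r}(y)=\delta_{1/r}u(x\delta_ry)$, and
\begin{equation}\label{scale}
(\D u^{x,r})_{ij}(y)=r^{1-j}(\D u)_{ij}(x\delta_ry).
\end{equation}
Every exponent in \eqref{scale} is negative. This is the source of the improvement at large scales.

We say that a polynomial field $u$ has {\it weight} $k$ if each $u_j$ is homogeneous of degree $k+j$ under the dilations.

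\begin{lemma}\label{finite}
Let $N$ be rigid. There is an integer $m$ such that, for each multi-index $\alpha$ with $|\alpha|=m$, we have $\partial^\alpha=L_\alpha\D$ for some differential operator $L_\alpha$ with polynomial coefficients. In particular, smooth contact fields on a domain are polynomial.
\end{lemma}

\begin{proof}
By rigidity there is $k_0\ge0$ such that $\D$ is injective on the fields of weight $k$ whenever $k\ge k_0$. Put $m=k_0+s$. Let $Tu$ be a left invariant derivative, homogeneous of degree $l\ge m$, of one coordinate of $u_j$. The functional $u\mapsto Tu(e)$ vanishes on all weights except $l-j\ge k_0$, so it factors through $\D$.

A functional on polynomials that vanishes in all but finitely many degrees is given by evaluating at $e$ a unique left invariant operator. Hence $T=T'\D$ with $T'$ left invariant. Finally, $\partial^\alpha$ is homogeneous of degree at least $m$, so it is a combination, with polynomial coefficients, of homogeneous left invariant operators of degree at least $m$.
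\end{proof}

\begin{lemma}\label{dual}
Let $N$ be rigid and let $C\subset\Lie n$ be an open cube. There are $c$ and $l$ with the following property. If $\psi\in C_c^\infty(C,\Lie n)$ satisfies $\int\langle\psi,V\rangle=0$ for all $V\in\Lie p$, then for every smooth field $u$ on $C$
$$
\Big|\int\langle\psi,u\rangle\Big|\le c\,\|\psi\|_{C^l}\sup_C|\D u| .
$$
\end{lemma}

\begin{proof}
Consider the finite dimensional space of polynomial fields of ordinary degree less than $m$. On it, integration against $\psi$ vanishes on $\ker\D$. It therefore agrees there with integration against $\D^t\zeta$, where $\D^t$ is the formal transpose, $\zeta$ belongs to a fixed finite dimensional space of test functions on $C$, and $\|\zeta\|\le c\sup|\psi|$. Thus the moments of $\psi'=\psi-\D^t\zeta$ of order less than $m$ vanish.

Fix $\chi\in C_c^\infty(C)$ of integral one. Integrating in one variable at a time, we can write any $\varphi\in C_c^\infty(C)$ as $(\int\varphi)\chi+\sum_i\partial_i\varphi_i$, with $\varphi_i\in C_c^\infty(C)$ and $\|\varphi_i\|_{C^l}\le c\|\varphi\|_{C^l}$. Doing this $m$ times gives
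$$
\psi'=\sum_{|\alpha|<m}c_\alpha\partial^\alpha\chi+\sum_{|\alpha|=m}\partial^\alpha\psi_\alpha ,
$$
and the vanishing of the moments forces $c_\alpha=0$, by induction on $|\alpha|$. By Lemma~\ref{finite},
$$
\int\langle\psi,u\rangle=\int\Big\langle\zeta+(-1)^m\sum_{|\alpha|=m} L_\alpha^t\psi_\alpha,\ \D u\Big\rangle .
$$
Take $l$ to be the largest order of the operators $L_\alpha$.
\end{proof}

\subsection{Complex characteristics}

The next lemma is used only for Theorem~\ref{main2}. It is a variant of Tanaka's reduction to the first stratum \cite{Tan}, combined with the Nullstellensatz argument of Guillemin, Quillen and Sternberg presented in \cite{OW}.

\begin{lemma}\label{char}
Let $F$ be a finite dimensional real vector space and let $\Sigma\subset\Lie g_{-1}\times F$. Suppose that there are no nonzero real linear maps $\xi:\Lie g_{-1}\to\C$ and $\zeta:F\to\C$ with $\xi(X)\zeta(\nu)=0$ for all $(X,\nu)\in\Sigma$. If an $F^*$-valued distribution $w$ on a domain satisfies $\tilde X\langle w,\nu\rangle=0$ for all $(X,\nu)\in\Sigma$, then $w$ is a polynomial.
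\end{lemma}

\begin{proof}
Let $\mathcal U$ be the complex enveloping algebra of $\Lie n$. Let $M$ be the quotient of $\mathcal U\otimes F$ by the left submodule generated by the elements $X\otimes\nu$, $(X,\nu)\in\Sigma$. It is a finitely generated graded module. It suffices to show that $\dim M<\infty$. Indeed, all homogeneous left invariant operators of large degree then annihilate $w$, and hence so do all $\partial^\alpha$ with $|\alpha|$ large.

Let $Z_1,\dots,Z_k$ be a homogeneous basis of $[\Lie n,\Lie n]$, listed from $\Lie g_{-s}$ up to $\Lie g_{-2}$, and put $M_i=M/(Z_1M+\dots+Z_iM)$. These are graded $\mathcal U$-modules, and $Z_i$ commutes with $\Lie n$ on $M_{i-1}$. Now $M_k$ is a module over the symmetric algebra of $\Lie g_{-1}\otimes\C$. Its fibre at $\xi\ne0$ is $(F\otimes\C)/{\rm span}\{\xi(X)\nu:(X,\nu)\in\Sigma\}$, which is zero by hypothesis. By the Nullstellensatz, $\dim M_k<\infty$.

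Suppose that $\dim M_i<\infty$. Being graded and bounded below, $M_{i-1}$ is then finitely generated over $\C[Z_i]$. The quotient $M_{i-1}/(Z_i-1)M_{i-1}$ is a finite dimensional representation of $\Lie n$ in which $Z_i$, a sum of commutators, acts as the identity. Taking traces shows that this quotient is zero. So $M_{i-1}$ is a torsion module over $\C[Z_i]$, and $\dim M_{i-1}<\infty$. The lemma follows by descending induction.
\end{proof}

\subsection{The group of the prolongation}\label{group}

Let $N$ be rigid. The construction that follows is standard (compare \cite{CO}), and we give it in the form that we need.

The algebra $\Lie p$ is graded by weight, and the weight spaces are the eigenspaces of $\ad E$, where $E\in\Lie p$ generates the dilations. The fields of negative weight span the algebra $\Lie p_-$ of right invariant fields. Those of nonnegative weight span $\Lie q_e$, where $\Lie q_x=\{V\in\Lie p:V(x)=0\}$. An element of $\Lie q_e$ that commutes with $\Lie p_-$ is left invariant, hence zero. In particular $\Lie p$ has trivial centre.

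Every derivation $\Delta$ of $\Lie p$ is inner. If $\Delta$ has degree $k\ne0$, then $k\Delta=[\ad E,\Delta]=-\ad(\Delta E)$. If it has degree $0$, then on $\Lie p_-$ it agrees with $\ad V$, where $V$ generates a group of graded automorphisms of $N$. By the previous paragraph and induction on the weight, $\Delta=\ad V$. Consequently
$$
\Exp:\Lie p\to P={\rm Aut}(\Lie p),\qquad \Exp V=e^{-\ad V},
$$
is a local diffeomorphism at $0$. It satisfies $g(\Exp V)g^{-1}=\Exp(gV)$.

Let $\widehat N$ be the homogeneous space of $P$ given by the orbit of the subspace $\Lie q_e$. Since $E\in\Lie q_e$, the algebra $\Lie q_e$ is its own normaliser, so $\dim\widehat N=\dim N$. The map $x\mapsto\Lie q_x=(\tau_x)_*\Lie q_e$ has constant rank, and it is injective because $(\tau_x)_*E$ vanishes only at $x$. We use it to regard $N$ as an open subset of $\widehat N$.

A smooth contact diffeomorphism $f$ between domains induces $f_*\in P$, and $f_*\Lie q_x=\Lie q_{f(x)}$. Thus $f$ is the restriction of $f_*$. In particular $P$ contains the translations and the graded automorphisms, and the flow of $V\in\Lie p$ is $\Exp tV$.

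Conversely, each $g\in P$ is a real analytic contact map on $N\cap g^{-1}N$. To see this we may assume that $g(e)=e$. Near $e$, the distribution $g_*\mathcal H$ is preserved by the flows of $\Lie p$, so it is left invariant and is given by a graded subspace of $\Lie n$. This subspace generates $\Lie n$ and has dimension $n$, so it is $\Lie g_{-1}$.

Fix a norm on $\Lie p$. For $y$ in a bounded set and for small $a\in\Lie n$ and $V\in\Lie p$, Taylor's formula gives
\begin{equation}\label{taylor}
y^{-1}\big((\Exp V)(ya)\big)=a+V(y)+O(|a|^2+\|V\|^2).
\end{equation}

\begin{lemma}\label{close}
Given $r,R>0$, there are $\eta_0,c>0$ with the following property. Let $x\in B(e,R)$, $0<\eta\le\eta_0$ and $g\in P$. Let $h:B(x,r)\to N$ be continuous, with $g\circ h$ also taking values in $N$. If
$$
|y^{-1}h(y)|\le\eta\quad\text{and}\quad|y^{-1}g(h(y))|\le\eta\qquad\text{on }B(x,r),
$$
then $g=\Exp V$ with $\|V\|\le c\eta$.
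\end{lemma}

\begin{proof}
Conjugating by $\tau_x$, we may take $x=e$. Then $|h(y)-y|$ and $|g(h(y))-y|$ are at most $c\eta$. Fix a Euclidean ball $O$ with closure in $B(e,r)$. For small $\eta$, Brouwer's theorem, applied to $z\mapsto z+y-h(z)$, shows that each $y\in O$ equals $h(z)$ for some $z$ with $|z-y|\le c\eta$. Hence $|g(y)-y|\le2c\eta$ on $O$.

Next we show that if $g_k\in P$ tend to the identity map uniformly on $O$, then $g_k\to1$ in $P$. For $V\in\Lie p$ and $y\in O$ we have
$$
g_k\big((\Exp tV)(y)\big)=(\Exp t\,g_kV)(g_k(y)).
$$
Suppose that $\|g_kV\|\to\infty$ along a subsequence. We may assume that $g_kV/\|g_kV\|\to W$. Putting $t=\tau/\|g_kV\|$, we get $(\Exp\tau W)(y)=y$ for all $\tau$ and all $y\in O$, which is impossible since $\|W\|=1$. So $g_kV$ is bounded. By the same identity, any limit point has the same local flow on $O$ as $V$. Hence $g_kV\to V$.

It follows that $g=\Exp V$, with $V$ as small as we wish when $\eta_0$ is small. The supremum over $O$ is a norm on $\Lie p$, so \eqref{taylor} gives $\|V\|\le c\eta+c\|V\|^2$, and the lemma follows.
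\end{proof}

In particular, two elements of $P$ that agree on an open subset of $N$ are equal.

\subsection{Quasiconformal maps}\label{qc}

The Pansu differential $Df(x)$ is the locally uniform limit, as $r\to0$, of the maps
$$
f_{x,r}(y)=\delta_{1/r}\big(f(x)^{-1}f(x\delta_ry)\big),
$$
provided that the limit exists and is a graded homomorphism. Its restriction to $\Lie g_{-1}$ is $A_f(x)$. Let $f$ be $K$-quasiconformal between domains of a nonabelian Carnot group $N$. We use the following results.

\begin{itemize}
\item[(Q1)] Each point has a neighbourhood on which $f$ is $\theta$-quasisymmetric, where the gauge $\theta$ depends only on $K$ and $N$. Conversely, locally $\theta$-quasisymmetric homeomorphisms are quasiconformal. Hence inverses and compositions of quasiconformal maps are quasiconformal. See \cite{HK} and \cite[Theorem 9.8]{HKST}.
\item[(Q2)] Almost everywhere, $Df$ exists and is an automorphism. The coordinates of $f$ have horizontal distributional derivatives in $L^Q_{loc}$, given by $\tilde Xf(x)=(\tau_{f(x)})_*A_f(x)X$. In particular $\tilde Xf_1=A_fX$. Also $|f(S)|=\int_SJ_f$ for measurable $S$, where $J_f=|\det Df|$. See \cite{Pan,HKST}.
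\item[(Q3)] If $Df(x)$ is a similarity for almost every $x$, then $f$ is $1$-quasiconformal and $C^\infty$. See \cite{CC}, and also \cite{CCLO}.
\end{itemize}

The image of $B$ under $Df(x)$ lies between the balls of radii $\|A_f(x)^{-1}\|^{-1}$ and $\|A_f(x)\|$, and both radii are optimal. Therefore, almost everywhere,
\begin{equation}\label{dist}
H_f:=\|A_f\|\,\|A_f^{-1}\|\le K,\qquad J_f\le\|A_f\|^Q\le H_f^Q\,J_f .
\end{equation}
Moreover $J_f(x)=\|A_f(x)\|^Q$ only if $Df(x)$ is a similarity.

\section{Proof of Theorem~\ref{main1}}\label{proof1}

In this section $N$ is rigid. For a continuous map $f$ with values in $\widehat N$, defined on $B(x,r)$, set
$$
\beta_f(x,r)=\inf_{g\in P}\ \sup_{y\in B}\big|y^{-1}g(f(x\delta_ry))\big| ,
$$
where the supremum is infinite unless $g(f(B(x,r)))\subset N$. This number does not change if $f$ is followed by an element of $P$. Since $P$ contains the translations and dilations, it also equals
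$$
\inf_{g\in P}\ \sup_{y\in B(x,r)}\big|\delta_{1/r}\big(y^{-1}g(f(y))\big)\big| .
$$
We shall deduce Theorem~\ref{main1} from the following statement.

\begin{theorem}\label{flat}
There is $\varepsilon>0$, depending only on $N$, with the following property. Let $f$ be a continuous map from a domain $\Omega\subset N$ into $N$. If every point of $\Omega$ has a neighbourhood $U$ with
$$
\liminf_{r\to0}\ \sup_{x\in U}\beta_f(x,r)<\varepsilon,
$$
then $f$ is the restriction of an element of $P$.
\end{theorem}

Fix a cube $C$ containing the closure of $B(e,2)$, and a number $L$ with $C\subset B(e,L-1)$. We begin at the infinitesimal level.

\begin{lemma}\label{linear}
There is a constant $c$ such that the following holds for every $R=2^k$, $k\ge1$. Let $u$ be a smooth field on $B(e,LR)$ with $|\D u|\le1$. Suppose that for every $x\in B(e,R)$ there is $V_x\in\Lie p$ with $|u-V_x|\le1$ on $B(x,1)$. Then there is $V\in\Lie p$ with
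$$
|u^{e,R}-V|\le ck/R\qquad\text{on }B.
$$
\end{lemma}

\begin{proof}
Fix a nonzero function $\chi\ge0$ in $C_c^\infty(B)$, and let $\Pi$ be the orthogonal projection onto $\Lie p$ in $L^2(\chi\,dy;\Lie n)$. Fix $y\in B$ and put $x=\delta_Ry$. For $1\le r\le R$ define
$$
v_r=\delta_r\big((\Pi u^{x,r})(e)\big)\in\Lie n .
$$
If $u$ belonged to $\Lie p$, then $v_r$ would equal $u(x)$. Subtracting $V_x$ from $u$ therefore shows that $|u(x)-v_1|\le c$, whence
\begin{equation}\label{e1}
|u^{e,R}(y)-\delta_{1/R}v_1|\le c/R .
\end{equation}

Now let $2\le r\le R$ and $w=u^{x,r}$. By \eqref{scale}, $|\D w|\le1/r$ on $C$. We have
$$
\delta_{1/r}(v_r-v_{r/2})=(\Pi w)(e)-\delta_{1/2}\big((\Pi w^{e,1/2})(e)\big).
$$
The right hand side is obtained by integrating $w$ against fixed test functions supported in $B$, and it vanishes for $w\in\Lie p$. By Lemma~\ref{dual}, its norm is at most $c/r$. Since $\delta_{r/R}$ has operator norm $r/R$, we get
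\begin{equation}\label{e2}
|\delta_{1/R}(v_r-v_{r/2})|\le c/R .
\end{equation}

Finally let $w=u^{e,R}$ and $V=\Pi w$. Then
$$
\delta_{1/R}v_R-V(y)=(\Pi w^{y,1})(e)-(\Pi w)(y).
$$
This expression also vanishes for $w\in\Lie p$. It is given by test functions supported in $B(e,2)$, whose $C^l$ norms are bounded independently of $y\in B$. By Lemma~\ref{dual} and \eqref{scale},
\begin{equation}\label{e3}
|\delta_{1/R}v_R-V(y)|\le c/R .
\end{equation}
Add \eqref{e1}, \eqref{e3} and the $k$ inequalities \eqref{e2} with $r=2,4,\dots,R$.
\end{proof}

\begin{lemma}\label{improve}
There are $R\ge2$ and $\varepsilon>0$ such that the following holds for $0<\eta\le\varepsilon$. If $f$ is continuous on $B(z,(LR+1)r)$ and $\beta_f(x,r)<\eta$ for all $x\in B(z,LRr)$, then $\beta_f(z,Rr)<\eta/2$.
\end{lemma}

\begin{proof}
We may take $z=e$ and $r=1$. The number $R=2^k$ is chosen at the end, and $\varepsilon$ is small in terms of $R$. Constants written $c$ do not depend on $R$, while those written $c_R$ may.

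For each $x\in B(e,LR)$ choose $g_x\in P$ such that $a_x(y)=y^{-1}g_x(f(y))$ satisfies $|a_x|\le\eta$ on $B(x,1)$. Replacing $f$ by $g_e\circ f$, we may assume that $g_e=1$. If $d(x,x')\le1/2$, then Lemma~\ref{close}, applied to $h=g_x\circ f$ on $B(x,1/2)$, gives $g_{x'}g_x^{-1}=\Exp W$ with $\|W\|\le c_R\eta$. A geodesic from $e$ to $x$ can be covered in at most $2LR+1$ such steps. Hence
$$
g_x^{-1}=\Exp V_x,\qquad \|V_x\|\le c_R\eta .
$$
On $B(x,1)$ we have $f(y)=(\Exp V_x)(ya_x(y))$. So $f$ takes values in $N$ there, and by \eqref{taylor} the function $a(y)=y^{-1}f(y)$ satisfies
\begin{equation}\label{local}
|a-V_x|\le\eta+c_R\eta^2\le2\eta\qquad\text{on }B(x,1).
\end{equation}

Let $S$ be a maximal $\frac12$-separated subset of $B(e,LR)$. Translating a fixed bump function and normalising, we obtain a smooth partition of unity $\{\chi_x\}_{x\in S}$ on $B(e,LR)$, with $\chi_x=0$ outside $B(x,1)$ and $\sum_x|\tilde X_i\chi_x|\le c$. Put $u=\sum_{x\in S}\chi_xV_x$. By \eqref{local}, $|u-a|\le2\eta$, and so $|u-V_x|\le4\eta$ on $B(x,1)$ for every $x\in B(e,R)$. Since $\D V_x=0$ and $\sum_x\tilde X_i\chi_x=0$,
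$$
(\D u)_{ij}=\sum_{x\in S}(\tilde X_i\chi_x)\,(V_x-a)_j ,
$$
and thus $|\D u|\le c\eta$. Apply Lemma~\ref{linear} to $u/(c\eta)$, and note that $|a^{e,R}-u^{e,R}|\le2\eta/R$. We obtain $V\in\Lie p$ with
$$
|a^{e,R}-V|\le c\eta k/R\qquad\text{on }B .
$$
As $|a|\le c_R\eta$, we also have $\|V\|\le c_R\eta$.

Now $\delta_{1/R}f(\delta_Ry)=y\,a^{e,R}(y)$. Taking $g=\Exp(-V)\circ\delta_{1/R}$ in the definition of $\beta_f$ and using \eqref{taylor}, we find
$$
\beta_f(e,R)\le ck2^{-k}\eta+c_R\eta^2 .
$$
Choose first $k$ with $ck2^{-k}<1/4$, and then $\varepsilon$ with $c_R\varepsilon<1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
Take $R$ and $\varepsilon$ from Lemma~\ref{improve}, and let $z\in\Omega$. There are $r_0>0$ with $B(z,2r_0)\subset\Omega$ and arbitrarily small $\rho>0$ such that $\beta_f(x,\rho)<\varepsilon$ on $B(z,r_0)$. By induction on $i$, Lemma~\ref{improve} gives
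$$
\beta_f(x,R^i\rho)<2^{-i}\varepsilon\qquad\text{whenever}\quad d(x,z)<r_0-2LR^i\rho .
$$
Put $r_1=r_0/(4LR)$ and choose $i$ with $r_1\le R^i\rho<Rr_1$. As $\rho\to0$ we have $i\to\infty$. Hence there are $g_k\in P$ such that $g_k\circ f$ tends to the identity uniformly on $B(z,r_1)$.

Fix a large $k_0$. Lemma~\ref{close}, applied to $h=g_{k_0}\circ f$, shows that the elements $g_kg_{k_0}^{-1}$ stay in a compact subset of $P$. So a subsequence of $g_k$ converges to some $g$, and $f=g^{-1}$ on $B(z,r_1)$. Since $\Omega$ is connected and elements of $P$ are determined by their germs, the same $g$ serves on all of $\Omega$.
\end{proof}

For quasiconformal maps, the hypothesis of Theorem~\ref{flat} is checked by compactness.

\begin{lemma}\label{blow}
Let $f_k:B(e,R_k)\to N$ be $\theta$-quasisymmetric embeddings, where $R_k\to\infty$. If $G_{f_k}$ converges almost everywhere to a constant matrix $G$, then $\liminf_k\beta_{f_k}(e,1)=0$.
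\end{lemma}

\begin{proof}
We follow $f_k$ by a translation and a dilation so that $f_k(e)=e$ and $d(e,f_k(y_0))=1$ for a fixed $y_0\ne e$. A subsequence then converges locally uniformly to a quasisymmetric embedding $F:N\to N$, whose image is open by invariance of domain. It is enough to prove that $F$ is the restriction of an element of $P$.

At a typical point $y$, the automorphisms $Df_k(y)$, normalised by dilations, have a subsequence converging to a graded automorphism $T$ with $T^{tr}T=G$ on $\Lie g_{-1}$. Since $T\in P$, we may replace $f_k$ and $F$ by $f_k\circ T^{-1}$ and $F\circ T^{-1}$. Thus we assume that $H_{f_k}\to1$ almost everywhere.

By (Q2) and \eqref{dist}, the functions $A_{f_k}$ are bounded in $L^Q_{loc}$, so they converge weakly to $A_F$. Let $S$ be a compact set on which $H_{f_k}\to1$ uniformly. Each neighbourhood of $F(S)$ eventually contains $f_k(S)$, so
$$
\int_S\|A_F\|^Q\le\liminf_k\int_S\|A_{f_k}\|^Q\le\limsup_k|f_k(S)|\le|F(S)|=\int_SJ_F .
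$$
By Egorov's theorem, countably many such sets cover almost all of $N$. In view of \eqref{dist}, $DF$ is almost everywhere a similarity, and the same is then true of $D(F^{-1})$. By (Q3), $F$ is a smooth contact diffeomorphism, and Section~\ref{group} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
(i) A $C^1_H$ contact map is continuously Pansu differentiable \cite{Mag}. The convergence $f_{x,r}\to Df(x)$ on $B$ is locally uniform in $x$. Indeed, $f_{x,r}$ carries the broken line given by \eqref{word} to a horizontal curve starting at $e$. Its velocity on the $l$-th segment tends to $A_f(x)X_{i_l}$, uniformly in $y\in B$ and locally uniformly in $x$. Its endpoint therefore converges in the same way.

Let $\Omega_0$ be a component of the nonempty open set where $A_f$, and hence $Df$, is invertible. Taking $g=Df(x)^{-1}\delta_{1/r}\tau_{f(x)}^{-1}$ shows that $\beta_f(x,r)\to0$ locally uniformly on $\Omega_0$. By Theorem~\ref{flat}, $f$ agrees on $\Omega_0$ with some $g\in P$. If $z$ is in the domain of $f$ and in the closure of $\Omega_0$, then $g(z)=f(z)\in N$, and $A_f(z)=A_g(z)$ is invertible. So $z\in\Omega_0$, and $\Omega_0$ is the whole domain.

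(ii) Suppose that for every $k$ there is a $(1+1/k)$-quasiconformal map $F_k$ that is not the restriction of an element of $P$. The hypothesis of Theorem~\ref{flat} fails for $F_k$ at some point. So there are $x_k$ arbitrarily near that point and arbitrarily small $r_k$ with $\beta_{F_k}(x_k,r_k)\ge\varepsilon/2$. By (Q1) we can choose them so that $F_k$ is $\theta$-quasisymmetric on $B(x_k,kr_k)$, with $\theta$ independent of $k$. The maps $f_k=F_k\circ\tau_{x_k}\circ\delta_{r_k}$ satisfy $G_{f_k}\to I$ by \eqref{dist}. This contradicts Lemma~\ref{blow}.

(iii) If the conclusion fails, then in the same way there are $x_k$ converging to a point of the domain, and $r_k\to0$, such that the maps $f_k=f\circ\tau_{x_k}\circ\delta_{r_k}$ are $\theta$-quasisymmetric on $B(e,k)$ and $\beta_{f_k}(e,1)\ge\varepsilon/2$. The hypothesis means that the mean oscillation of $G_f$ on $B(x,r)$ tends to zero with $r$, locally uniformly in $x$. So the mean oscillation of $G_{f_k}$ on each fixed ball tends to zero. As the $G_{f_k}$ are uniformly bounded, a subsequence converges almost everywhere to a constant. Again this contradicts Lemma~\ref{blow}.
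\end{proof}

\section{Quasiconformal maps of arbitrary distortion}\label{proof2}

We turn to Theorem~\ref{main2}, and first verify its hypotheses in the two listed cases. Suppose that $\Lie n$ has a strata preserving derivation that is diagonalisable over $\R$ and has kernel $\R X\oplus\R Z$, with $X\in\Lie g_{-1}$ and $Z\in\Lie g_{-s}$. Let $\Lie n^+$ and $\Lie n^-$ be the sums of its eigenspaces with positive and with negative eigenvalues. Then $\Lie a=\R X\oplus\Lie n^+$ and $\Lie b=\R X\oplus\Lie n^-$ define a split pair.

\begin{ex}\label{free}
Let $\Lie n$ be free of step $s\ge2$ on $X_1,\dots,X_n$, with $n\ge3$. Then $G_0=GL^+(n,\R)$ is irreducible on $\Lie g_{-1}$. Consider the derivation with eigenvalues $1$, $1-s$, $0$ on $X_1$, $X_2$, $X_3$, and $s^2$ on the other generators. A bracket of length at most $s$ that involves one of the other generators has positive eigenvalue. A bracket of degrees $(d_1,d_2,d_3)$ in the first three has eigenvalue $d_1-(s-1)d_2$. So the kernel is spanned by $X_3$ and $(\ad X_1)^{s-1}X_2$, and there is a split pair.

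If $s\ge3$, then $\Lie p=\Lie p_-\rtimes\Lie{gl}(n,\R)$ by \cite{War}. Every automorphism of $\Lie p$ preserves the nilradical $\Lie p_-$, so every element of $P$ normalises the left translations. By Theorem~\ref{main2}, every quasiconformal map between domains is thus a graded automorphism followed by a translation.
\end{ex}

\begin{ex}\label{parab}
Let $\alpha$ be a simple root of a split real simple Lie algebra. Let $\Lie g_{-j}$, $j\ge1$, be the sum of the root spaces whose roots contain $\alpha$ with coefficient $j$. The Levi factor acts irreducibly on $\Lie g_{-1}$. The step $s$ is the coefficient of $\alpha$ in the highest root $\gamma$, and we assume that $s\ge2$.

If $\pm\alpha$ and $\pm\gamma$ are the only roots in the plane that they span, choose $H$ in the Cartan subalgebra at which these roots vanish and no others do. The kernel of $\ad H$ on $\Lie n$ is the sum of the root spaces of $\alpha$ and $\gamma$, so there is a split pair.

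It remains to see when this condition fails. If $\alpha$ is not orthogonal to $\gamma$, then $\Lie n$ is a Heisenberg algebra. Otherwise the roots in the plane form a system of type $A_1\times A_1$, $B_2$ or $G_2$, and the first type is the good one. Type $G_2$ gives the step three nilradical in $G_2$. Type $B_2$ requires that $\alpha$ be long and that $(\alpha+\gamma)/2$ be a root. In Bourbaki's numbering, this happens only for $\alpha_1$ in $B_l$ and $\alpha_l$ in $C_l$, where $s=1$, and for $\alpha_2$ in $F_4$, where $s=3$.
\end{ex}

Now fix a split pair $(X,\mu)$ with its subalgebras $\Lie a$ and $\Lie b$. Let $\Lie a'$ be a graded complement of $\R X$ in $\Lie a$. It contains $[\Lie a,\Lie a]$, so it is an ideal of $\Lie a$. Choose $Z\in\Lie g_{-s}$ with $\mu(Z)=1$. Then $\Lie c=\Lie a'\oplus\R Z$ is a graded subalgebra complementary to $\Lie b$. The homogeneous dimensions of $\Lie a$ and $\Lie c$ satisfy
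\begin{equation}\label{count}
Q_{\Lie c}=Q_{\Lie a}+s-1>Q_{\Lie a}.
\end{equation}

The product map $\Lie c\times\Lie b\to N$ is a diffeomorphism, since it is one near the origin and it commutes with dilations. So we can write uniquely
$$
y=h(y)\exp(z(y)Z)\,b,\qquad h(y)\in\Lie a',\quad z(y)\in\R,\quad b\in\Lie b .
$$
The map $\pi=(h,z)$ identifies $N/\exp\Lie b$ with $\Lie c$, and commutes with dilations. For $a\in\Lie a'$, $W\in\Lie g_{-s}$ and $q\in\exp\R X$ we have
\begin{equation}\label{pi}
\begin{gathered}
\pi(aq)=(a,0),\qquad \pi(aW)=(a+h(W),\mu(W)),\\
\pi(qy)=(qh(y)q^{-1},z(y)).
\end{gathered}
\end{equation}
Nilpotent groups are unimodular, so $N/\exp\Lie b$ has an $N$-invariant measure. Being invariant under $\exp\Lie c$, it is Lebesgue measure on $\Lie c$. Therefore
\begin{equation}\label{ball}
|\pi(B(y,r))|=c\,r^{Q_{\Lie c}}\qquad\text{for all $y$ and $r$}.
\end{equation}

\begin{lemma}\label{null}
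Let $\phi$ be quasiconformal on an open set $U$, and let $D\subset\exp\Lie a$ be compact. Then $|\pi(\phi(pD))|=0$ for almost every $p$ with $pD\subset U$.
\end{lemma}

\begin{proof}
Let $S$ be a compact set with $SD\subset U$. For small $r$ and $y\in SD$, put $\sigma_r(y)=\diam\phi(B(y,r))$. Local quasisymmetry gives $\sigma_r(y)^Q\le c|\phi(B(y,r))|$. By (Q2) and Fubini's theorem, $\int_{SD}\sigma_r^Q\le cr^Q$. By H\"older's inequality, $\int_{SD}\sigma_r^{Q_{\Lie c}}\le cr^{Q_{\Lie c}}$.

Cover $D$ by at most $cr^{-Q_{\Lie a}}$ balls $B(a_i,r)$ with $a_i\in D$. By \eqref{ball},
$$
|\pi(\phi(pD))|\le c\sum_i\sigma_r(pa_i)^{Q_{\Lie c}},\qquad p\in S .
$$
Haar measure is right invariant, so the integral of the right hand side over $S$ is at most $cr^{Q_{\Lie c}-Q_{\Lie a}}$. By \eqref{count} this tends to zero with $r$.
\end{proof}

Let $f$ be quasiconformal on a domain $\Omega$. For $v\in\Lie n$ define, almost everywhere,
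$$
W_v(x)=Df(x)^{-1}\big((\Ad_{f(x)^{-1}}v)_s\big)\in\Lie g_{-s}.
$$
If $f$ were smooth, this would be the top component of the pullback of a right invariant field. At this stage we do not even know that it is locally integrable.

\begin{lemma}\label{const}
Let $v\in\Lie n$ and $\ell>0$. For almost every $p$ such that $p\exp([0,\ell]X)\subset\Omega$,
$$
\mu(W_v(p))=\mu\big(W_v(p\exp\ell X)\big).
$$
\end{lemma}

\begin{proof}
Put $r_k=1/k$, $t_k=r_k^s$ and
$$
\phi_k=f^{-1}\circ\tau_{\exp t_kv}\circ f .
$$
These maps are quasiconformal. On each compact subset of $\Omega$ they are eventually defined, and they tend uniformly to the identity.

Write $q=p\exp\ell X$. After discarding a null set of points $p$, we may assume two things. First, $f$ is Pansu differentiable at $p$ and $q$, and $f^{-1}$ is Pansu differentiable at $f(p)$ and $f(q)$. Second, the conclusion of Lemma~\ref{null} holds at $p$ for every $\phi_k$ and every set $D=\Delta\exp([0,\ell]X)$ to which it applies, where $\Delta$ is a closed Euclidean ball of rational radius about $0$ in $\Lie a'$. Fix one such $\Delta$ with $pD\subset\Omega$. Left translations preserve the measure on $N/\exp\Lie b$, so we may take $p=e$.

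For large $k$, define continuous maps
$$
\Phi_k=(h_k,z_k):\Delta\times[0,\ell]\to\Lie a'\times\R,\qquad \Phi_k(a,\tau)=\pi\big(\phi_k(a\exp\tau X)\big).
$$
The image of $\Phi_k$ has measure zero, and $h_k(a,\tau)\to a$ uniformly. We claim that
\begin{equation}\label{ends}
\begin{aligned}
z_k/t_k&\to\mu(W_v(p))&&\text{uniformly on }\{h_k=0,\ \tau=0\},\\
z_k/t_k&\to\mu(W_v(q))&&\text{uniformly on }\{h_k=0,\ \tau=\ell\}.
\end{aligned}
\end{equation}

To prove this, let $x$ be $p$ or $q$. For $\rho>0$ we have the identity
$$
\delta_{1/\rho}\big(x^{-1}\phi_k(x\delta_\rho y)\big)=(f^{-1})_{f(x),\rho}\Big(\delta_{1/\rho}\big(t_k\Ad_{f(x)^{-1}}v\big)\,f_{x,\rho}(y)\Big).
$$
If $\rho_k\to0$ and $r_k/\rho_k\to\kappa\in[0,1]$, then $\delta_{1/\rho_k}(t_kw)\to\kappa^sw_s$ for every $w\in\Lie n$. Since $\Lie g_{-s}$ is central, it follows that
\begin{equation}\label{limit}
\delta_{1/\rho_k}\big(x^{-1}\phi_k(x\delta_{\rho_k}y)\big)\to y\exp\big(\kappa^sW_v(x)\big)
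\end{equation}
locally uniformly in $y$.

Suppose that $h_k(a_k,0)=0$ along a subsequence. Then $a_k\to0$. Put $\rho_k=\max\{r_k,d(e,a_k)\}$. Along a further subsequence, $\delta_{1/\rho_k}a_k\to a\in\Lie a'$ and $r_k/\rho_k\to\kappa$, where $\max\{\kappa,d(e,a)\}=1$. Apply $\pi$ to \eqref{limit} and use \eqref{pi}. This gives
$$
0=a+\kappa^sh(W_v(p)),\qquad z_k(a_k,0)/\rho_k^s\to\kappa^s\mu(W_v(p)).
$$
The first equation rules out $\kappa=0$. The second then gives $z_k(a_k,0)/t_k\to\mu(W_v(p))$, which proves the first line of \eqref{ends}.

For the second line, write $aq=qa^*$ with $a^*=q^{-1}aq\in\Lie a'$, and put $y=q^{-1}\phi_k(qa^*)$. By \eqref{pi}, $h_k(a,\ell)=0$ if and only if $h(y)=0$, and $z_k(a,\ell)=z(y)$. So the same argument applies with $x=q$.

Suppose now that the two limits in \eqref{ends} differ, and let $\lambda$ lie strictly between them. For a suitable choice of sign and for large $k$, the function $\tilde z_k=\pm(z_k-\lambda t_k)$ is negative on the first set in \eqref{ends} and positive on the second. Also $h_k\ne0$ on $\partial\Delta\times[0,\ell]$. Hence the linear homotopy from $(h_k,\tilde z_k)$ to $(h_k,\tau-\ell/2)$ has no zero on the boundary of $\Delta\times[0,\ell]$. For large $k$, neither has the linear homotopy from $(h_k,\tau-\ell/2)$ to $(a,\tau-\ell/2)$.

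So $\Phi_k$ has Brouwer degree $\pm1$ at the point $(0,\lambda t_k)$. Its image then contains a neighbourhood of that point, although it has measure zero. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $(X_0,\mu_0)$ be a split pair. Its orbit
$$
\Sigma=\{(gX_0,\ \mu_0\circ g^{-1}):g\in G_0\}
$$
consists of split pairs. By irreducibility, the vectors $gX_0$ include a basis $X_1,\dots,X_n$ of $\Lie g_{-1}$. Let $F\subset\Lie g_{-s}^*$ be the span of the covectors $\mu_0\circ g^{-1}$. Let $f$ be $K$-quasiconformal on $\Omega$, and for $\nu\in F$ put $\nu_x=\nu\circ Df(x)^{-1}\in\Lie g_{-s}^*$. From the definition of $W_v$,
\begin{equation}\label{W}
\nu(W_v(x))=
\begin{cases}
\nu_x(v)&\text{if }v\in\Lie g_{-s},\\
\nu_x([v,f_1(x)])&\text{if }v\in\Lie g_{-s+1}.
\end{cases}
\end{equation}

We first show that $Df$ and $(Df)^{-1}$ are locally essentially bounded. Let $(X,\mu)\in\Sigma$. By Lemma~\ref{const} and \eqref{W}, for each $\ell\in\R$ we have $\mu_{p\exp\ell X}=\mu_p$ for almost every $p$ whose segment lies in $\Omega$. By \eqref{dist}, $|\mu_x|$ is comparable to $\|A_f(x)\|^{-s}$, with constants depending only on $K$, $\mu$ and $N$. Apply this along the broken lines \eqref{word}. For each $x_0\in\Omega$ we obtain $r>0$ such that, for every $y\in B(e,2r)$,
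$$
c^{-1}\|A_f(p)\|\le\|A_f(py)\|\le c\,\|A_f(p)\|\qquad\text{for almost every }p\in B(x_0,r).
$$
By Fubini's theorem there is one $p\in B(x_0,r)$, with $A_f(p)$ invertible, for which this holds for almost every $y\in B(e,2r)$. Together with \eqref{dist}, this gives the required bounds on $B(x_0,r)$.

The functions $W_v$ are therefore locally bounded, and Lemma~\ref{const} implies that
$$
\tilde X\mu(W_v)=0\qquad\text{for all }(X,\mu)\in\Sigma
$$
in the sense of distributions. The set $\Sigma$ satisfies the hypothesis of Lemma~\ref{char}. Indeed, if $\xi(gX_0)\,\zeta(\mu_0\circ g^{-1})=0$ on the connected group $G_0$, then one of the two analytic factors vanishes identically, so $\xi=0$ or $\zeta=0$. We conclude that, for $\nu\in F$, all the functions in \eqref{W} agree almost everywhere with polynomials. From now on $\nu_x$ denotes the polynomial representative. By continuity, $\nu_x([v,f_1(x)])$ is a polynomial on all of $\Omega$ for every $v\in\Lie g_{-s+1}$.

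Thus $f_1(x)$ solves a system of linear equations whose coefficients and right hand sides are polynomials in $x$. We check that the coefficient matrix is injective at every $x\in\Omega$. The subspace
$$
\{Y\in\Lie g_{-1}:\nu([v,Y])=0\text{ for all }\nu\in F,\ v\in\Lie g_{-s+1}\}
$$
is $G_0$-invariant. It is proper because $[\Lie g_{-s+1},\Lie g_{-1}]=\Lie g_{-s}$, so it is zero. By the local bounds on $Df$ and $(Df)^{-1}$, there is a graded automorphism $T$, a limit of differentials at points tending to $x$, such that $\nu_x=\nu\circ T^{-1}$ for all $\nu\in F$. Since $\nu_x([v,Y])=\nu([T^{-1}v,T^{-1}Y])$, injectivity follows. By Cramer's rule, $f_1$ is smooth.

Finally, in exponential coordinates, the identity in (Q2) expresses $\tilde X_if_j$ as a polynomial in $f_1,\dots,f_{j-1}$ and $\tilde X_if_1$. A continuous function with smooth horizontal derivatives is smooth, because $\Lie g_{-1}$ generates $\Lie n$. By induction on $j$, every $f_j$ is smooth. The same argument applies to $f^{-1}$, so $f$ is a $C^\infty$ diffeomorphism. Cases (i) and (ii) were verified in Examples~\ref{free} and~\ref{parab}.
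\end{proof}

\end{document}
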